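\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{formula}{}[section]
\newtheorem{proposition}[formula]{Proposition}
\newtheorem{corollary}[formula]{Corollary}
\newtheorem{lemma}[formula]{Lemma}
\newtheorem{theorem}[formula]{Theorem}
\newtheorem{question}{Question}
\newtheorem{problem}{Problem}

\theoremstyle{definition}
\newtheorem{definition}[formula]{Definition}
\newtheorem{construction}[formula]{Construction}
\newtheorem{agreement}[formula]{Agreement}

\theoremstyle{remark}
\newtheorem{remark}[formula]{Remark}

\newcommand{\B}{\mathbb B}
\newcommand{\C}{\mathbb C}
\newcommand{\A}{\mathcal A}
\newcommand{\J}{\mathcal J}
\newcommand{\U}{\boldsymbol U}
\newcommand{\m}{\boldsymbol m}
\newcommand{\hG}{\widehat\Gamma}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\age}{age}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\tr}{tr}

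\begin{document}

\title[Orbit spaces of non-free actions on the complex ball]{Orbit spaces of non-free actions\\ on the complex ball of large dimension\\ are of general type}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{22E40, 57S30, 57R18, 14G35, 32N15, 14E08}

\keywords{Non-free action, orbit space, complex hyperbolic lattice, ball quotient, variety of general type, free algebra of automorphic forms}

\begin{abstract}
We study orbit spaces $\mathbb B^n/\Gamma$ of lattices $\Gamma\subset PU(n,1)$, that is, orbit spaces of finite groups acting on complex hyperbolic manifolds of finite volume. In small dimensions many of them are rational varieties. We prove that there is $n_0$ such that for $n\geqslant n_0$ every such orbit space is of general type. The lattice need not be arithmetic or cocompact, and its torsion is arbitrary. Moreover, the canonical volume of a smooth model is at least $1-e^{-cn}$ times the value it has for a closed manifold of the same hyperbolic volume. Hence in large dimensions $\mathbb B^n/\Gamma$ is never $\mathbb CP^n$ or a toric, rational or uniruled variety, the algebra of automorphic forms is never free, and each birational class contains the orbit spaces of only finitely many lattices up to conjugacy.
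\end{abstract}
\maketitle
\tableofcontents

\section*{Introduction}
A finite group acting non-freely on a complicated manifold can have a very simple orbit space. N.Yu.~Erokhovets \cite{E24} studied this phenomenon for subgroups of $\mathbb Z_2^m$ acting on real moment-angle manifolds, asking when the orbit space is a manifold and when it is a sphere. His geometric examples, like those of A.Yu.~Vesnin and A.D.~Mednykh \cite{VM99}, come from right-angled polytopes, and one would like to know which geometries admit actions of this kind (see \cite{E24b}). In real hyperbolic geometry all constructions based on Coxeter polytopes stop in a finite dimension, by the theorem of E.B.~Vinberg \cite{V84}. Its proof counts faces of polytopes. In complex hyperbolic geometry there are no Coxeter polytopes, and the corresponding questions on large dimensions have remained open (see \cite{B16}).

We consider the complex hyperbolic space $\B^n$, that is the unit ball in $\C^n$, and an arbitrary lattice $\Gamma\subset PU(n,1)$. By Selberg's lemma the spaces $\B^n/\Gamma$ are exactly the orbit spaces of finite groups of holomorphic isometries of complex hyperbolic manifolds of finite volume. They are quasi-projective varieties. For $n\geqslant2$ such a space is never a sphere, because the K\"ahler class survives in a compact quotient. The role of the sphere $S^2=\C P^1$ passes to $\C P^n$ and to other rational varieties.

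\begin{question}\label{Q1}
For which $n$ can $\B^n/\Gamma$ be $\C P^n$, a toric variety, or any rational variety?
\end{question}
\begin{question}\label{Q2}
For which $n$ can the algebra of automorphic forms of a lattice be free, as the algebra of invariants of a finite reflection group is?
\end{question}
\begin{question}\label{Q3}
How many lattices can have orbit spaces birational to a given variety?
\end{question}

Our main result is Theorem \ref{th:main}. Recall that the \emph{canonical volume} of an $n$-dimensional variety $X$ is the birational invariant
$$
\Vol(X)=\limsup_{k\to\infty}\frac{n!}{k^n}\dim H^0(\widetilde X,kK_{\widetilde X}),
$$
where $\widetilde X$ is a smooth projective model. The variety is \emph{of general type} if $\Vol(X)>0$. We write $\vol$ for the Riemannian volume in the metric of holomorphic sectional curvature $-4$. We prove that \emph{there are absolute constants $n_0$ and $c>0$ such that for $n\geqslant n_0$ and any lattice $\Gamma\subset PU(n,1)$ the variety $X=\B^n/\Gamma$ is of general type, and}
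$$
\Vol(X)\geqslant(1-e^{-cn})\,n!\left(\frac{n+1}{\pi}\right)^n\vol X.
$$
For a closed complex hyperbolic manifold there is equality without the factor $1-e^{-cn}$. Thus in large dimensions fixed points and cusps cost only an exponentially small part of the canonical volume.

It follows that in {\bf Questions \ref{Q1}} and {\bf\ref{Q2}} \emph{the dimension is bounded} (Corollaries \ref{cor:rat} and \ref{cor:free}). These are complex counterparts of Vinberg's theorem. Combined with the criterion of M.A.~Mikhailova and C.~Lange, the theorem also gives a topological statement: \emph{for $n\geqslant n_0$ the orbit space is never piecewise linearly homeomorphic to $\C P^n$} (Corollary \ref{cor:PL}). The answer to {\bf Question \ref{Q3}} for $n\geqslant n_0$ is \emph{finitely many, up to conjugacy} (Corollary \ref{cor:fin}).

The restriction on the dimension is necessary. Rational orbit spaces arise in \cite{DM86,CHL05}, free algebras of automorphic forms are constructed in \cite{WW21}, and the unirational moduli space of cubic threefolds is birational to a quotient of $\B^{10}$ \cite{ACT11}. In particular, $n_0\geqslant11$.

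Earlier results in the opposite direction assume either the absence of torsion or arithmeticity. B.~Bakker and J.~Tsimerman \cite{BT18} proved that for a neat lattice and $n\geqslant6$ the toroidal compactification has ample canonical class. For arithmetic groups over imaginary quadratic fields the singularities were studied by N.~Behrens \cite{Be12}. For such groups, under further restrictions, S.~Horinaga, Y.~Maeda and T.~Yamauchi \cite{HMY25} proved general type in large even dimensions, and Y.~Maeda and K.~Ohara \cite{MO25} proved finiteness results for free algebras. The analogous theorems for Siegel and orthogonal modular varieties are in \cite{T82,GHS07,Ma18,VS17}. In these arithmetic situations integrality restricts the eigenvalues of torsion elements, and volumes are given by exact formulas. Neither tool is available for a general lattice: the singularities can be non-canonical in any dimension, and the orders of stabilizers are unbounded.

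We follow the scheme of Y.-S.~Tai \cite{T82} and V.A.~Gritsenko, K.~Hulek and G.K.~Sankaran \cite{GHS07}: we count the conditions under which an automorphic form extends to a smooth model. We bound their number by the volumes of certain tubes around the fixed sets of elements of age less than $1$. These tubes can be enlarged so that their volume grows exponentially in $n$, and it remains to control the overlaps of the enlarged tubes. The main new ingredient is a substitute for the Margulis lemma with constants independent of the dimension (Proposition \ref{prop:central} and Theorem \ref{th:types}). Its proof uses the commutator arguments of G.~Frobenius and H.~Zassenhaus (see \cite[Chapter VIII]{Ra72}) and the polynomial method of \cite{DGS77}. The expansion of tubular neighbourhoods was applied to reflection groups in a fixed dimension by J.~Raimbault \cite{R22}.

The plan of the paper is the following.

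In Section \ref{sec:ball} we fix the notation and recall the structure of cusps and elliptic elements.

In Section \ref{sec:small} we study elements close to the identity and show that those of bounded rank are rare (Proposition \ref{prop:eta}).

In Section \ref{sec:junior} we count the eigenspace decompositions of elements of age less than $1$ near a given point (Theorem \ref{th:types}).

In Section \ref{sec:tubes} we deduce that the tubes have exponentially small relative volume (Theorem \ref{th:tubes}).

In Section \ref{sec:ext} we give a sufficient condition for an automorphic form to extend (Proposition \ref{prop:ext}).

In Section \ref{sec:count} we estimate the codimension of the space of forms satisfying this condition.

In Section \ref{sec:main} we prove the main theorem and its corollaries.

\section{The complex ball and its lattices}\label{sec:ball}

\begin{agreement}
The letters $C$ and $c$ denote positive absolute constants, which may change from line to line. ``For large $n$'' means ``for $n$ greater than an absolute constant''.
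\end{agreement}

Let $V=\C^{n+1}$, $n\geqslant2$, carry a Hermitian form $\langle\cdot,\cdot\rangle$ of signature $(n,1)$, linear in the first argument. The ball $\B=\B^n$ is the set of negative lines in $V$. We represent its points by vectors with $\langle x,x\rangle=-1$. Then $\cosh d(x,y)=|\langle x,y\rangle|$, and the sectional curvature lies in $[-4,-1]$.

A point $x$ defines the positive definite form $|v|_x^2=\langle v,v\rangle+2|\langle v,x\rangle|^2$. We denote the corresponding operator norm by $\|\cdot\|_x$. Elements of $U(n,1)$ fixing the point $x$ are unitary for $|\cdot|_x$. The transvection along the geodesic from $x$ to $y$ is self-adjoint for $|\cdot|_x$ and has the eigenvalues $e^{\pm d(x,y)},1,\dots,1$. Hence for any operator $A$
\begin{equation}\label{eq:lip}
\|A\|_y\leqslant e^{2d(x,y)}\|A\|_x.
\end{equation}

Throughout the paper $\Gamma\subset PU(n,1)$ is a lattice, $\hG$ is its full preimage in $U(n,1)$, and $X=\B/\Gamma$. An element of $\hG$ is elliptic (this includes the scalars), loxodromic or parabolic. It is diagonalizable unless it is parabolic. A \emph{cusp} is the fixed point in $\partial\B$ of a parabolic element of $\Gamma$. We use the standard structure theory of lattices of rank one (see \cite{GR70,Pa98}). There are finitely many conjugacy classes of elliptic elements in $\Gamma$ and finitely many orbits of cusps. The complement in $X$ of any open horoball neighbourhoods of the cusps is compact. The stabilizers of cusps are described as follows.

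\begin{construction}[Coordinates at a cusp]\label{con:cusp}
A cusp can be represented by a null vector $\xi$ such that the group $Z_\xi$ of vertical translations in its stabilizer $\Gamma_\xi$ is generated by $\sigma_\xi=1+i\langle\cdot,\xi\rangle\xi$. Choose a null vector $\xi'$ with $\langle\xi',\xi\rangle=1$ and identify $\{\xi,\xi'\}^\perp\simeq\xi^\perp/\C\xi$ with $\C^{n-1}$. The points of $\B$ are the lines spanned by
$$
\xi'+z+i\zeta\xi,\qquad z\in\C^{n-1},\quad\zeta\in\C,\quad h=2\operatorname{Im}\zeta-|z|^2>0.
$$
The \emph{height} $h=h_\xi(x)=|\langle x,\xi\rangle|^{-2}$ is $\Gamma_\xi$-invariant, and its level sets are compact modulo $\Gamma_\xi$. The volume element is proportional to $h^{-n-1}\,dh\,d(\operatorname{Re}\zeta)\,dz$, where $dz$ is the Lebesgue measure. The element $\sigma_\xi$ acts by $\zeta\mapsto\zeta+1$. We put $q=e^{2\pi i\zeta}$, so that $|q|^2=e^{-2\pi(h+|z|^2)}$. The group $\Gamma_\xi$ commutes with all real translations of $\zeta$. The quotient $\Gamma_\xi/Z_\xi$ acts faithfully on $\C^{n-1}$ as a crystallographic group with unitary linear parts.
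\end{construction}

\begin{definition}
Let $g\ne1$ be an elliptic element of $\Gamma$. We identify it with its unique lift to $\hG$ that fixes a negative vector. Let $U_1,\dots,U_l$ be the eigenspaces of this lift with eigenvalues different from $1$, and write these eigenvalues as $e^{2\pi i\alpha_j}$, $0<\alpha_j<1$. The spaces $U_j$ are positive definite and pairwise orthogonal. Put $s_j=\dim U_j$. We call the unordered set $\U=\{U_1,\dots,U_l\}$ the \emph{type} of $g$, and $s=\sum s_j$ the \emph{rank} of $g$ and of $\U$. Denote by $v_j$ the orthogonal projection of a vector $v$ to $U_j$, and put
$$
\age g=\sum_js_j\alpha_j,\qquad\mu_g(x)=\sum_j\alpha_j|x_j|^2\quad(x\in\B).
$$
We call $g$ \emph{junior} if $\age g<1$. The age of any matrix of finite order is defined by the same formula.
\end{definition}

The numbers $e^{2\pi i\alpha_j}$ are also the nontrivial eigenvalues of $g$ on the tangent space at a fixed point. For any $v\in V$ we have
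\begin{equation}\label{eq:gvv}
\langle gv,v\rangle=\langle v,v\rangle+\sum_j(e^{2\pi i\alpha_j}-1)|v_j|^2.
\end{equation}

\begin{lemma}\label{lem:r0}
There is an absolute integer $r_0\geqslant2$ with the following property. If an element of $\Gamma_\xi/Z_\xi$ has finite order and its linear part has age less than $1$, then its order divides $r_0$. In particular, a junior element fixing a cusp has rank less than $r_0$.
\end{lemma}
\begin{proof}
The element has the same order as its linear part $A$, which preserves a lattice in $\C^{n-1}$. Suppose that a primitive root of unity of degree $d\geqslant3$ is an eigenvalue of $A$. Then for each $a$ coprime to $d$ one of the numbers $e^{\pm2\pi ia/d}$ is an eigenvalue. Hence
$$
\age A\geqslant\sum_{0<a<d/2,\ (a,d)=1}\frac ad\geqslant\frac{\varphi(d)^2}{8d},
$$
where $\varphi$ is Euler's function. The right side tends to infinity, so $d$ is bounded.

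If an elliptic element fixes $\xi$, then all its spaces $U_j$ lie in $\xi^\perp$, and its linear part has the same nontrivial eigenvalues with the same multiplicities. If the element is junior, then all $\alpha_j\geqslant1/r_0$, and so $s<r_0$.
\end{proof}

We will often use the following unfolding formula. Let $\Gamma$ act on a countable set of indices $Y$ with stabilizers $\Gamma_Y$, and let $\Theta_Y\subset\B$ be an equivariant family of measurable sets. Then
\begin{equation}\label{eq:unfold}
\sum_{[Y]}\vol(\Theta_Y/\Gamma_Y)=\int_X\#\{Y\colon x\in\Theta_Y\}\,d\vol(x).
\end{equation}
Here and below square brackets denote summation over representatives of $\Gamma$-orbits.

\section{Elements close to the identity}\label{sec:small}

Put $\A_x=\{\gamma\in\hG\colon\|\gamma-1\|_x\leqslant1/8\}$ and $[a,b]=aba^{-1}b^{-1}$. The next lemma is a form of the Zassenhaus lemma. We include the proof to show that the constant does not depend on $n$.

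\begin{lemma}\label{lem:zass}
Let $a,b\in\A_x$, $W_1=\{a,b\}$, and $W_{j+1}=\{[u,w]\colon u\in W_1,\ w\in W_j\}$. Then the group $\langle a,b\rangle$ is nilpotent, and $\|w-1\|_x\leqslant1/24$ for $w\in W_j$, $j\geqslant2$. If none of the sets $W_j$, $j\geqslant2$, contains a parabolic element, then $ab=ba$.
\end{lemma}
\begin{proof}
For $u,w\in\A_x$ we have
$$
\|[u,w]-1\|_x\leqslant2\|u-1\|_x\|w-1\|_x(8/7)^2\leqslant\tfrac13\|w-1\|_x.
$$
For $j\geqslant2$ the set $W_j$ lies in the discrete group $\hG\cap SU(n,1)$. Hence $W_{j+1}=\{1\}$ for some $j\geqslant1$, and $\langle a,b\rangle$ is nilpotent.

Take the least such $j$ and assume that $j\geqslant2$. Then $W_j$ contains an element $y=[u,w]\ne1$, and $y$ is central in $\langle a,b\rangle$. On an eigenspace $E$ of $y$ with the eigenvalue $\lambda$ we have $uwu^{-1}=\lambda w$. All eigenvalues of $w$ have positive real parts, so $\tr(w|_E)\ne0$ and $\lambda=1$. Thus $y$ is a nontrivial unipotent element, and it is parabolic.
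\end{proof}

\begin{corollary}\label{cor:zass}
Any two elliptic elements of $\A_x$ commute. Any two non-elliptic elements of $\A_x$ have the same fixed points in $\partial\B$.
\end{corollary}
\begin{proof}
A nilpotent group generated by two elements of finite order is finite. So in the first case the image of $\langle a,b\rangle$ in $\Gamma$ has no parabolic elements. In the second case this image is a discrete nilpotent group. It is therefore elementary, and its limit set is the set of fixed points of each of its non-elliptic elements.
\end{proof}

The following fact is known with better constants (see \cite{Pa98}).

\begin{corollary}\label{cor:horo}
The horoballs $\{h_\xi\geqslant16\}$ at different cusps are disjoint, and for $H\geqslant16$
$$
\sum_{[\xi]}\vol(\{h_\xi\geqslant H\}/\Gamma_\xi)\leqslant(16/H)^n\vol X.
$$
\end{corollary}
\begin{proof}
We have $\|\sigma_\xi-1\|_x=|\xi|_x^2=2/h_\xi(x)$, so $\sigma_\xi\in\A_x$ on the horoball. This gives the first claim. Each volume in the sum is proportional to $H^{-n}$.
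\end{proof}

\begin{definition}
Assume that $n\geqslant4r_0$. Put
$$
\mathcal L=\{\gamma\in\hG\colon1\leqslant\rk(\gamma-1)\leqslant2r_0\},\qquad
\eta(x)=\min\Bigl(\frac18,\ \inf_{\gamma\in\mathcal L}\|\gamma-1\|_x\Bigr).
$$
\end{definition}

The set $\mathcal L$ projects injectively to $\Gamma\setminus\{1\}$. Hence $\eta(x)>0$, and the infimum is attained if it is finite.

\begin{proposition}\label{prop:eta}
For each $a>0$ there is a constant $C(a)$ such that for $n\geqslant\max(4r_0,a+2)$
$$
\int_X\eta^{-a}\,d\vol\leqslant C(a)\,n^{2r_0}\vol X.
$$
\end{proposition}
\begin{proof}
Define the \emph{core} of $\gamma\in\mathcal L$ to be its fixed set in $\B$ if it is elliptic, its axis if it is loxodromic, and its cusp if it is parabolic. We claim that the elements of $\mathcal L\cap\A_x$ have at most $M=2(n+2)^{2r_0}+1$ different cores. By Corollary \ref{cor:zass} the non-elliptic ones have a common core, and the elliptic ones have a common eigenbasis. The core of an elliptic element is the set of negative lines in one of its eigenspaces. This eigenspace is a coordinate subspace of dimension or codimension at most $2r_0$. The claim follows.

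For a core $Y$ let $\Theta_Y(t)$ be the set of points $x$ such that $\|\gamma-1\|_x\leqslant t$ for some $\gamma\in\mathcal L$ with the core $Y$. Fix $R>0$. Move each point of $\B\setminus Y$ by the distance $R$ away from $Y$, along the geodesic orthogonal to $Y$, or issuing from $Y$ if $Y$ is a cusp. This mapping is injective and $\Gamma_Y$-equivariant. Since the curvature is at most $-1$, the norms of the corresponding normal Jacobi fields are nondecreasing and satisfy $|J|''\geqslant|J|$. So the Jacobian of the mapping is at least $\cosh^{2n-1}R$. By \eqref{eq:lip} it sends $\Theta_Y(t)\setminus Y$, where $t=e^{-2R}/8$, into $\Theta_Y(1/8)$. Applying \eqref{eq:unfold} twice we obtain
\begin{multline*}
\vol\{x\in X\colon\eta(x)\leqslant t\}\leqslant\sum_{[Y]}\vol(\Theta_Y(t)/\Gamma_Y)\leqslant\\
\leqslant\frac{M\vol X}{\cosh^{2n-1}R}\leqslant\frac{M\vol X}{\cosh^{2a+2}R}\leqslant(32t)^{a+1}M\vol X
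\end{multline*}
for all $t<1/8$. It remains to integrate this estimate against $at^{-a-1}dt$.
\end{proof}

\section{Junior elements near a point}\label{sec:junior}

\begin{definition}
We call a junior element \emph{reduced} if all its numbers $\alpha_j$ are less than $1/2$. In Sections \ref{sec:junior}--\ref{sec:count} a \emph{reflection} is an elliptic element of rank $1$ and order $2$. Let $\J$ be the set of all reduced elements and all reflections in $\Gamma$. For $x\in\B$ put
$$
\J_x=\{g\in\J\colon\mu_g(x)\leqslant\varepsilon\},
$$
where $\varepsilon$ is the absolute constant chosen in Lemma \ref{lem:eps}.
\end{definition}

\subsection{Two lemmas on matrices}
The first lemma is the usual bound for sets with few distances (compare \cite{DGS77}).

\begin{lemma}\label{lem:few}
Let $S$ be a set of invertible $N\times N$ matrices. Assume that $\tr(a^{-1}b)$, for different $a,b\in S$, takes at most $L$ values, none of which is $N$. Then $|S|\leqslant(N^2+1)^L$.
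\end{lemma}
\begin{proof}
For $a\in S$ put $P_a(b)=\prod_t(\tr(a^{-1}b)-t)$, where $t$ runs over these values. This is a polynomial of degree at most $L$ in the entries of $b$. It vanishes on $S\setminus\{a\}$ but not at $a$. Hence the polynomials $P_a$ are linearly independent.
\end{proof}

A junior element can have any rank, and it may have no power with a bounded exponent that is close to the identity. An example is $\alpha_j=2^{-j}$, $s_j=1$, with $l$ large. Nevertheless, some bounded power of it almost commutes with any other given junior element.

\begin{lemma}\label{lem:unitary}
There is an absolute constant $Q_0$ with the following property. Let $u$, $v$ be unitary matrices of the same size such that $u-1$ and $v-1$ have trace norm at most $14$. Then $\|[u,v^m]-1\|\leqslant1/64$ for some $m$ with $1\leqslant m\leqslant Q_0$.
\end{lemma}
\begin{proof}
Let $e_1,e_2,\dots$ be an orthonormal eigenbasis of $v$ with eigenvalues $\lambda_i$, ordered so that $|\lambda_i-1|$ does not increase. Then $|\lambda_i-1|\leqslant14/i$. Put $a=u-1$ and $w_i=|ae_i|^2=|a^*e_i|^2$. We have $\sum w_i\leqslant28$. Estimating the operator norms of $a(v^m-1)$ and $(v^m-1)a$ by their Hilbert--Schmidt norms we get
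$$
\|[u,v^m]-1\|\leqslant2\Bigl(\sum_iw_i|\lambda_i^m-1|^2\Bigr)^{1/2}.
$$

Let $\delta=1/800$. By Dirichlet's theorem there is an integer $D(i)$ such that for any $i$ numbers $\lambda$ on the unit circle some $m$ with $1\leqslant m\leqslant D(i)$ satisfies $|\lambda^m-1|\leqslant\delta$ for all of them. Define $i_0=0$ and $i_{j+1}=i_j+14D(i_j)/\delta$. For some $j\leqslant28/\delta^2$ the sum of $w_i$ over $i_j<i\leqslant i_{j+1}$ is at most $\delta^2$. Choose $m\leqslant D(i_j)$ for the eigenvalues with $i\leqslant i_j$. For $i>i_{j+1}$ we also have $|\lambda_i^m-1|\leqslant14m/i\leqslant\delta$. Therefore $\sum w_i|\lambda_i^m-1|^2\leqslant28\delta^2+4\delta^2$, and $2\sqrt{32}\,\delta<1/64$.
\end{proof}

\begin{lemma}\label{lem:eps}
The absolute constants $Q_0\in\mathbb N$ and $\varepsilon\in(0,1)$ can be chosen so that for all $x\in\B$ and $g,g',g''\in\J_x$ the following holds.
\begin{enumerate}
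\item $\|g^{\pm1}\|_x\leqslant\sqrt2$.
\item If $b=g'$ or $b=g'^{-1}g''$, then $\|[g,b^m]-1\|_x\leqslant1/32$ for some $1\leqslant m\leqslant Q_0$.
\item If $g$, $g'$ are reflections, then $\|(gg')^m-1\|_x\leqslant1/16$ for some $1\leqslant m\leqslant Q_0$.
\end{enumerate}
\end{lemma}
\begin{proof}
All norms are taken with respect to $|\cdot|_x$. The projection to $U_j$ is the sum of the operators $\langle\cdot,u\rangle u$ over an orthonormal basis of $U_j$. So its trace norm is at most $\sum|u|_x^2=s_j+2|x_j|^2$. Hence the trace norm of $g-1$ is at most $2\pi(1+2\varepsilon)$. By \eqref{eq:gvv} we have $\cosh d(x,gx)\leqslant1+2\pi\varepsilon$.

Let $t$ be the transvection from $x$ to $gx$. Then $g_*=t^{-1}g$ is unitary, and the differences $g^{\pm1}-g_*^{\pm1}$ have rank at most $2$ and norm at most $C\sqrt\varepsilon$. For small $\varepsilon$ this gives (1) and shows that $g_*-1$ has trace norm at most $7$. So Lemma \ref{lem:unitary} gives (2) for $g_*,g_*',g_*''$ with the bound $1/64$. For reflections $g_*g_*'-1$ has rank at most $6$. After enlarging $Q_0$, Dirichlet's theorem gives (3) for $g_*,g_*'$ with the bound $1/32$. All the words involved have length at most $4Q_0+2$, so it remains to decrease $\varepsilon$.
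\end{proof}

\subsection{Elements of bounded rank}
From now on $n$ is large.

\begin{lemma}\label{lem:pack}
Let $W\subset V$ be a subspace of dimension at most $r_0$. There are at most $\eta(x)^{-C}$ elements $g\in\J_x$ with $(g-1)V\subset W$.
\end{lemma}
\begin{proof}
The operators $g-1$ lie in the span of the operators $\langle\cdot,u\rangle u'$ with $u,u'\in W$. This normed space has real dimension at most $2r_0^2$, and $\|g-1\|_x\leqslant3$. For different $g$, $g'$ we have $g^{-1}g'\in\mathcal L$, so $\|g-g'\|_x\geqslant\eta(x)/2$. The claim follows by comparing volumes of balls.
\end{proof}

\begin{lemma}\label{lem:cuspcase}
If all elements of a set $S\subset\J_x$ fix a cusp $\xi$, then $|S|\leqslant(n/\eta(x))^C$.
\end{lemma}
\begin{proof}
Consider their linear parts as real orthogonal matrices of size $2n-2$. They preserve a common lattice, and by Lemma \ref{lem:r0} each of them fixes a subspace of real codimension less than $2r_0$. So for two different linear parts $A$, $A'$ the number $2n-2-\tr(A^{-1}A')$ is an integer between $1$ and $8r_0$. By Lemma \ref{lem:few} there are at most $n^C$ linear parts. If $g$ has the linear part $A$, then $(g-1)V$ lies in the preimage in $\xi^\perp$ of the image of $A-1$. This space has dimension at most $r_0$, and Lemma \ref{lem:pack} applies.
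\end{proof}

\begin{lemma}\label{lem:nocusp}
Assume that no cusp is fixed by all elements of a set $S\subset\J_x$. Then the elements $\gamma\in\hG$ with $\|\gamma-1\|_x\leqslant1/16$ have a common eigenbasis.
\end{lemma}
\begin{proof}
For such $\gamma$ and $g\in S$ we have $g\gamma g^{-1}\in\A_x$. If $\gamma$ were parabolic, then by Corollary \ref{cor:zass} every $g\in S$ would fix its cusp. Hence all these elements are diagonalizable, and they commute by Lemma \ref{lem:zass}.
\end{proof}

\begin{lemma}\label{lem:refl}
The set $\J_x$ contains at most $(n/\eta(x))^C$ reflections.
\end{lemma}
\begin{proof}
By Lemma \ref{lem:cuspcase} we can assume that these reflections have no common cusp. Take the basis from Lemma \ref{lem:nocusp}. By Lemma \ref{lem:pack} there are at most $\binom{n+1}2\eta(x)^{-C}$ reflections $g\in\J_x$ such that the line $(g-1)V$ lies in a coordinate $2$-plane.

Let $g\ne g'$ be two of the remaining reflections, and take $m$ from Lemma \ref{lem:eps}(3). The matrix $\gamma=(gg')^m$ is diagonal and has determinant $1$. The image of $\gamma-1$ lies in the plane $(g-1)V+(g'-1)V$. If $\gamma\ne1$, then this image has dimension at least $2$, so the plane is a coordinate one, which is excluded. Thus $gg'$ has order at most $Q_0$ and at most two eigenvalues different from $1$. By Lemma \ref{lem:few} there are at most $n^C$ remaining reflections.
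\end{proof}

\subsection{Reduced elements}
The eigenvalues of a reduced element $g$ have arguments in $[0,\pi)$. Together with \eqref{eq:gvv} this gives two properties:
\begin{gather}
\tr(g|_E)\ne0\quad\text{for any $g$-invariant subspace }E\ne0;\label{eq:tr}\\
\operatorname{Im}\langle gu,u\rangle>0\quad\text{if }gu\ne u.\label{eq:im}
\end{gather}
The first step of the next proof is an indefinite version of Frobenius' lemma on unitary matrices whose spectrum lies in an open semicircle.

\begin{proposition}\label{prop:central}
Let $S\subset\J_x$ be a set of reduced elements without a common cusp, let $\Delta\subset\hG$ be the group generated by $S$, and put $Q=Q_0!$. Then for all $g',g''\in S$ the elements $g'^{\,Q}$ and $(g'^{-1}g'')^Q$ are central in $\Delta$.
\end{proposition}
\begin{proof}
First we show that any $a\in\hG$ with $\|a-1\|_x\leqslant1/32$ commutes with any $g\in S$. By Lemmas \ref{lem:eps}(1) and \ref{lem:nocusp} the elements $a$ and $a'=gag^{-1}$ have a common eigenbasis. Assume that $a\ne a'$. Then $av=\lambda v$ and $a'v=\lambda'v$ for some $v\ne0$ and $\lambda\ne\lambda'$. The vector $u=g^{-1}v$ satisfies $au=\lambda'u$. In particular $gu\ne u$, and $\langle v,u\rangle\ne0$ by \eqref{eq:im}. Two eigenvectors of $a$ with different eigenvalues are orthogonal unless $a$ is loxodromic and they represent its two fixed points. By Corollary \ref{cor:zass} the element $a'$ then has the same two fixed points. So $g$ preserves the pair of lines $\C u$, $\C v$, and it exchanges them. Its trace on their span is zero, contrary to \eqref{eq:tr}.

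Now let $b=g'$ or $b=g'^{-1}g''$, and let $g\in S$. Take $m$ from Lemma \ref{lem:eps}(2). The element $a=[g,b^m]$ is diagonalizable by Lemma \ref{lem:nocusp}, and it is central in $\Delta$ by the first step. On an eigenspace of $a$ with the eigenvalue $\lambda$ we have $b^{-m}gb^m=\lambda g$. Taking traces and using \eqref{eq:tr} we obtain $\lambda=1$. So $a=1$, and $g$ commutes with $b^Q$.
\end{proof}

\begin{theorem}\label{th:types}
For large $n$, any $x\in\B$ and any $s\geqslant1$ the elements of $\J_x$ of rank $s$ have at most
$$
\left(\frac{n}{\eta(x)}\right)^C\left(\frac{\varepsilon n}8\right)^s
$$
different types.
\end{theorem}
\begin{proof}
We can assume that $\varepsilon n\geqslant8$. By Lemmas \ref{lem:refl} and \ref{lem:cuspcase} it suffices to consider the set $S$ of reduced elements of $\J_x$ in the case when they have no common cusp. Then the center of $\Delta=\langle S\rangle$ contains no parabolic elements. Hence $V=\bigoplus V_\chi$, where the center acts on $V_\chi$ by the character $\chi$. Each $V_\chi$ is $\Delta$-invariant.

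For $g\in S$ write $\alpha_j=\beta_j+k_j/Q$, where $k_j$ is an integer and $0\leqslant\beta_j<1/Q$. Let $g_0$ and $g_1$ act on $U_j$ by $e^{2\pi i\beta_j}$ and $e^{2\pi ik_j/Q}$ respectively, and trivially on $\ker(g-1)$. Then $g=g_0g_1$ and $g_1^Q=1$. Since $g$ is junior, $\rk(g_1-1)<Q$. The operator $g_0$ has the same eigenspaces as $g^Q$, so by Proposition \ref{prop:central} it is scalar on each $V_\chi$. The eigenspaces of $g$ are the nonzero intersections of eigenspaces of $g_0$ and $g_1$. Thus the type of $g$ is determined by $g_1$, by $\ker(g_0-1)$ and by the set of the other eigenspaces of $g_0$.

Let us count the operators $g_1$. For $g,g'\in S$ put $u=g_1^{-1}g_1'$. On $V_\chi$ this operator is proportional to $g^{-1}g'$. So by Proposition \ref{prop:central} the operator $u^Q$ acts on $V_\chi$ by a scalar $\nu$. If $\dim V_\chi>2Q$, then $u$ has a nonzero fixed vector in $V_\chi$, and $\nu=1$. In any case $\nu^{\dim V_\chi}=\det(u|_{V_\chi})^Q=1$. Hence the order of $u$ divides $Q\cdot(2Q)!$. Also $u$ has at most $2Q$ eigenvalues different from $1$, counted with multiplicity. By Lemma \ref{lem:few} there are at most $n^C$ operators $g_1$.

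Now fix a basis of $V$ compatible with the decomposition $\bigoplus V_\chi$. If $g$ has rank $s$, the data coming from $g_0$ amount to a set of $j\leqslant s$ basis vectors and a partition of this set. The numbers $B_j$ of partitions of a $j$-element set have the generating function $\sum B_jR^j/j!=\exp(e^R-1)$. Taking $R=16/\varepsilon$ we get
$$
\binom{n+1}jB_j\leqslant\exp(e^R)\left(\frac{n+1}R\right)^j\leqslant C\left(\frac{\varepsilon n}8\right)^s.
$$
Summation over $j\leqslant s\leqslant n$ finishes the proof.
\end{proof}

\section{Volumes of tubes around the fixed sets}\label{sec:tubes}

\begin{construction}[The tube of a type]\label{con:tube}
From now on a type means the type of an element of $\J$. Let $\U=\{U_1,\dots,U_l\}$ be a type of rank $s$, and let $\Gamma_{\U}$ be its stabilizer in $\Gamma$. Put $U=\bigoplus U_j$ and $d=n-s$. The negative lines in $U^\perp$ form a ball $F\simeq\B^d$, which is the fixed set of each element of type $\U$. There are finitely many such elements. Any point of $\B$ has the form
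$$
x=\sqrt{1+|z|^2}\,p+z,\qquad p\in F,\quad z=(z_1,\dots,z_l)\in U,
$$
where the pair of vectors $(p,z)$ is unique up to a common scalar of modulus $1$. Here $|z|=\sinh d(x,F)$, and the volume element is
\begin{equation}\label{eq:fermi}
(1+|z|^2)^d\,dz\,d\vol_F(p).
\end{equation}
For $g$ of type $\U$ we have $\mu_g(x)=\sum\alpha_j|z_j|^2$. Define the $\Gamma_{\U}$-invariant \emph{tube}
$$
T_{\U}(t)=\{x\in\B\colon\mu_g(x)\leqslant t\text{ for some }g\in\J\text{ of type }\U\}.
$$
\end{construction}

\begin{theorem}\label{th:tubes}
For large $n$ we have
$$
\sum_{[\U]}\vol\bigl(T_{\U}(4/n)/\Gamma_{\U}\bigr)\leqslant e^{-cn}\vol X.
$$
\end{theorem}
\begin{proof}
Put $\tau=4/n$ and assume that $\tau\leqslant\varepsilon/4$. On a real ray in $U$ with the coordinate $y=|z|^2$ the tube $T_{\U}(t)$ is given by $y\leqslant tb$, where $b\geqslant1$ depends only on the ray. By \eqref{eq:fermi} the radial part of the volume element is proportional to $y^{s-1}(1+y)^ddy$. We have
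\begin{gather*}
\int_0^{\tau b}y^{s-1}(1+y)^ddy\leqslant\frac{(\tau b)^s}s\Bigl(1+\frac{\varepsilon b}4\Bigr)^d,\\
\int_{\varepsilon b/2}^{\varepsilon b}y^{s-1}(1+y)^ddy\geqslant\frac{(\varepsilon b)^s}{2s}\Bigl(1+\frac{\varepsilon b}2\Bigr)^d.
\end{gather*}
Put $\theta=(1+\varepsilon/4)/(1+\varepsilon/2)\in(1/2,1)$. Integrate over all rays and over a fundamental domain of $\Gamma_{\U}$ in $F$, and divide by the order of the kernel of the action on $F$. This gives
$$
\vol(T_{\U}(\tau)/\Gamma_{\U})\leqslant2\Bigl(\frac4{\varepsilon n}\Bigr)^s\theta^{n-s}\vol(T_{\U}(\varepsilon)/\Gamma_{\U}).
$$
By \eqref{eq:unfold}, Theorem \ref{th:types} and Proposition \ref{prop:eta} the sum of $\vol(T_{\U}(\varepsilon)/\Gamma_{\U})$ over the orbits of types of rank $s$ is at most $n^C(\varepsilon n/8)^s\vol X$. So the sum in the theorem is at most
$$
2n^C\sum_{s=1}^n2^{-s}\theta^{n-s}\vol X\leqslant2n^{C+1}\theta^n\vol X.\qedhere
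$$
\end{proof}

\begin{remark}\label{rem:lattice}
In particular, each tube has a quotient of finite volume. So for $d\geqslant1$ the group $\Gamma_{\U}$ acts on $F$ as a lattice. Any cusp $\xi$ of this lattice is a cusp of $\Gamma$. Since $\xi\perp U$, the vertical translations at $\xi$ act trivially on $U$, and $Z_\xi\subset\Gamma_{\U}$.
\end{remark}

\section{A condition when an automorphic form extends}\label{sec:ext}

Let $k\geqslant2$ and $w=k(n+1)$. A holomorphic $k$-canonical form on $\B$, or simply a \emph{$k$-form}, corresponds to a holomorphic function $f$ on the cone of negative vectors that is homogeneous of degree $-w$. In an affine chart with coordinates $z_1,\dots,z_n$ the form is a constant multiple of $f\cdot(dz_1\wedge\dots\wedge dz_n)^k$. Its invariant pointwise norm is $|f(x)|$, where $\langle x,x\rangle=-1$.

\begin{definition}
Denote by $S_k$ the space of $\Gamma$-invariant $k$-forms that are square integrable on $X$. At each cusp a form $f\in S_k$ has a Fourier--Jacobi expansion
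$$
f(\xi'+z+i\zeta\xi)=\sum_{m\geqslant1}\vartheta_m(z)q^m.
$$
Denote by $S_k'\subset S_k$ the subspace of forms such that at all cusps $\vartheta_m=0$ for $m<r_0k$.
\end{definition}

The space $S_k$ is finite-dimensional.

Let $g\ne1$ be elliptic with eigenspaces $U_1,\dots,U_l$. The torus $(S^1)^l$ acts on $V$ by scalars on the spaces $U_j$ and trivially on their orthogonal complement. Any $k$-form is the sum of its weight components $f_{\m}$, $\m=(m_1,\dots,m_l)\in\mathbb Z^l_{\geqslant0}$, where $f_{\m}$ is homogeneous of degree $m_j$ along $U_j$. Put
$$
v_g(f)=\min\Bigl\{\sum_j\alpha_jm_j\colon f_{\m}\ne0\Bigr\},\qquad v_g(0)=\infty.
$$
Equivalently, take any fixed point $p$ of $g$ and linear coordinates on the chart $p+p^\perp$ that diagonalize $g$. Give the coordinates along $U_j$ the weight $\alpha_j$, and the other coordinates the weight $0$. Then $v_g(f)$ is the least weight of a monomial in the Taylor series of $f$.

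\begin{definition}
Denote by $S_k''\subset S_k'$ the subspace of forms with $v_g(f)\geqslant k$ for all $g\in\J$.
\end{definition}

The next lemma explains why reduced elements and reflections are enough.

\begin{lemma}\label{lem:square}
If $f\in S_k''$, then $v_g(f)\geqslant k(1-\age g)$ for every junior element $g$.
\end{lemma}
\begin{proof}
For $g\in\J$ this is clear. A junior element $g\notin\J$ has exactly one eigenvalue with $\alpha_j\geqslant1/2$, counted with multiplicity, and $g^2\ne1$. Hence $\age g^2=2\age g-1$, that is $1-\age g^2=2(1-\age g)$. So $g^2$ is junior, and repeated squaring leads to $\J$ in a finite number of steps. The weight of each coordinate for $g^2$ is at most twice its weight for $g$, whence $v_{g^2}(f)\leqslant2v_g(f)$. Therefore the inequality for $g^2$ implies the inequality for $g$.
\end{proof}

The group $\Gamma$ has a neat normal subgroup of finite index. Its orbit space has a canonical smooth projective toroidal compactification (see \cite{AMRT}, and \cite{Mok12} for non-arithmetic lattices). Dividing by the finite quotient group we obtain a normal projective variety $\overline X\supset X$. Near the boundary divisor of a cusp $\xi$ it is the quotient of the domain
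$$
\{(q,z)\in\C\times\C^{n-1}\colon|q|^2<e^{-2\pi(16+|z|^2)}\}
$$
by the properly discontinuous action of $\Gamma_\xi/Z_\xi$. Let $X^0\subset X$ be the image of the set of points with trivial stabilizers. Let $\widetilde X\to\overline X$ be a projective resolution of singularities that is an isomorphism over $X^0$. The following is a variant of the Reid--Tai criterion \cite{Re80,T82}.

\begin{proposition}\label{prop:ext}
Any $f\in S_k''$ extends from $X^0$ to a holomorphic section of $kK_{\widetilde X}$.
\end{proposition}
\begin{proof}
It suffices to check regularity at a general point $e$ of a prime divisor $E\subset\widetilde X\setminus X^0$. Take a small polydisk centered at $e$ with coordinates $(t,y)$, $y\in\C^{n-1}$, in which the complement of $X^0$ is $\{t=0\}$. It maps to a chart $\Omega/G$ of $\overline X$. Here $\Omega$ is an open subset of $\B$ or of the domain above, and $G$ is the finite stabilizer of a point $o\in\Omega$ lying over the image of $e$.

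Over $X^0$ the mapping $\Omega\to\Omega/G$ is a covering. Let $g\in G$ be the monodromy around $E$, and let $r$ be its order. After the substitution $t=u^r$ we obtain a holomorphic lift $\Phi(u,y)$ with values in $\Omega$ such that $\Phi(e^{2\pi i/r}u,y)=g\Phi(u,y)$. Choose coordinates $z_1,\dots,z_n$ centered at $o$ in which $g$ is diagonal with eigenvalues $e^{2\pi ia_j}$, $0\leqslant a_j<1$. If $o\in\B$, take them linear. Then $z_j\circ\Phi=t^{a_j}\varphi_j(t,y)$ with holomorphic $\varphi_j$. So the pullback of $dz_1\wedge\dots\wedge dz_n$ has order at least $a-1$ in $t$, where $a=\sum a_j$.

The form $f$ is holomorphic on $\Omega$. Indeed, at a cusp it is a constant multiple of $f\cdot(q^{-1}dq\wedge dz)^k$, where $dz$ is the standard holomorphic volume form on $\C^{n-1}$, and $f$ is divisible by $q^{r_0k}$. This settles the cases $g=1$ and $a\geqslant1$.

Let $0<a<1$. If $o\in\B$, then $g$ is junior, and the pullback of the form has order at least $v_g(f)+k(a-1)$. This is nonnegative by Lemma \ref{lem:square}. Otherwise $E$ is mapped to the boundary. The eigenvalues of the linear part of $g$ on $\C^{n-1}$ are among its eigenvalues at $o$, so $r\leqslant r_0$ by Lemma \ref{lem:r0}. The function $q\circ\Phi$ vanishes exactly on $\{u=0\}$. Hence the pullback of $q^{-1}dq\wedge dz$ has at most a logarithmic pole, while the function $f\circ\Phi$ has order at least $r_0k/r\geqslant k$ in $t$.
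\end{proof}

\section{The number of conditions}\label{sec:count}

In this section $n$ is large, $\Gamma$ is fixed, and $k\to\infty$. The terms $o(1)$ and $O(\cdot)$ may depend on $n$ and $\Gamma$. By the \emph{mass} of a form we mean the measure $|f|^2d\vol$. Define $\beta_k$ by $\beta_k^{-1}=\int_{\B}\cosh^{-2w}d(x,y)\,d\vol(y)$. Formula \eqref{eq:fermi} with $d=0$ gives
$$
\beta_k=\frac{(w-1)\cdots(w-n)}{\pi^n}=(1+o(1))\Bigl(\frac{n+1}\pi\Bigr)^nk^n.
$$

\subsection{Estimates of Bergman kernels}
Both lemmas of this subsection are standard.

\begin{lemma}\label{lem:dim}
We have $\dim S_k\geqslant(1-o(1))\beta_k\vol X$.
\end{lemma}
\begin{proof}
For $k\geqslant2$ the reproducing kernel of $S_k$ is the absolutely convergent sum over $\Gamma$ of the translates of the weighted Bergman kernel $\beta_k(-\langle x,y\rangle)^{-w}$ of the ball (see \cite{G58}). The dimension is the integral over $X$ of the value of this kernel on the diagonal. This value is nonnegative and is at least
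$$
\beta_k\Bigl(1-\sum_{\gamma\ne1}\cosh^{-w}d(x,\gamma x)\Bigr).
$$
The sum tends to zero at each point with trivial stabilizer. Now apply Fatou's lemma.
\end{proof}

\begin{lemma}\label{lem:conc}
Let $N\subset\Gamma$ be a subgroup, and let $\Omega\subset\B/N$ be a relatively compact measurable set. Let $W_k$ be finite-dimensional spaces of $N$-invariant $k$-forms that are square integrable on $\B/N$. If for large $k$ each form in $W_k$ has at least half of its mass in $\Omega$, then $\dim W_k\leqslant(2\vol\Omega+o(1))\beta_k$.
\end{lemma}
\begin{proof}
For an orthonormal basis $\{f_i\}$ of $W_k$ put $K(x)=\sum|f_i(x)|^2$. This is the maximum of $|f(x)|^2$ over the unit ball of $W_k$, and $\dim W_k\leqslant2\int_\Omega K$. For fixed $\rho>0$ the mean value inequality in the chart $x+x^\perp$ gives
$$
|f(x)|^2\leqslant(1+o(1))\beta_k\int_{d(x,y)\leqslant\rho}|f(y)|^2\,d\vol(y).
$$
Hence $K(x)\leqslant(1+o(1))\beta_k\,\#\{\gamma\in N\colon d(x,\gamma x)\leqslant2\rho\}$. So $K/\beta_k$ is uniformly bounded on $\Omega$, and its upper limit is at most $1$ at the points with trivial stabilizers. The claim follows from the reverse Fatou lemma.
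\end{proof}

\subsection{Conditions at the cusps}

\begin{proposition}\label{prop:cusps}
For large $n$ we have $\dim S_k/S_k'\leqslant(e^{-n}+o(1))\beta_k\vol X$.
\end{proposition}
\begin{proof}
Fix a cusp $\xi$ and a small $\delta>0$. The functions $\vartheta_m$ are sections of the $m$-th power of a fixed line bundle on a compact complex torus of dimension $n-1$. So they span a space of dimension $O(m^{n-1})$, uniformly in $k$. Thus the vanishing of $\vartheta_m$ for all $m\leqslant\delta k$ imposes $O(\delta^nk^n)$ conditions.

Let $W_k$ be the image of $S_k$ under the mapping $f\mapsto\sum_{\delta k<m<r_0k}\vartheta_mq^m$. Each term of this sum is a $\Gamma_\xi$-invariant form on $\B$. By Construction \ref{con:cusp} its mass on $\B/\Gamma_\xi$ is finite, and with respect to this mass the height has a density proportional to $h^{w-n-1}e^{-2\pi mh}$. So for large $k$ the mean values of $h$ and $1/h$ are
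$$
\frac{w-n}{2\pi m}\leqslant\frac n\delta\qquad\text{and}\qquad\frac{2\pi m}{w-n-1}\leqslant\frac{7r_0}n.
$$
By Markov's inequality each term has at least half of its mass in the compact set
$$
\Omega=\{n/(28r_0)\leqslant h\leqslant4n/\delta\}/\Gamma_\xi.
$$
Different terms are orthogonal both on $\Omega$ and on its complement. So the same holds for each form in $W_k$, and Lemma \ref{lem:conc} applies. Sum over the orbits of cusps, use Corollary \ref{cor:horo}, and let $\delta\to0$. We obtain
$$
\limsup_{k\to\infty}\beta_k^{-1}\dim S_k/S_k'\leqslant2\Bigl(\frac{448r_0}n\Bigr)^n\vol X.\qedhere
$$
\end{proof}

\subsection{Conditions along the fixed sets}

\begin{proposition}\label{prop:fixed}
For large $n$ we have $\dim S_k'/S_k''\leqslant(e^{-cn}+o(1))\beta_k\vol X$.
\end{proposition}
\begin{proof}
Fix a type $\U$ and use the notation of Construction \ref{con:tube}. Let $M$ be the set of all $\m$ such that $\sum\alpha_jm_j<k$ for some $g\in\J$ of type $\U$. Put $\Pi f=\sum_{\m\in M}f_{\m}$ and $W_k=\Pi S_k'$. The forms in $W_k$ are $\Gamma_{\U}$-invariant. A form $f\in S_k'$ lies in $S_k''$ if and only if $\Pi f=0$ for one type from each of the finitely many $\Gamma$-orbits. By Lemma \ref{lem:conc} and Theorem \ref{th:tubes} it suffices to find a compact set $\Omega\subset T_{\U}(4/n)/\Gamma_{\U}$, independent of $k$, that contains at least half of the mass of each form in $W_k$ for large $k$.

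Let $N\subset\Gamma_{\U}$ be the subgroup of finite index preserving each $U_j$. It commutes with the torus $(S^1)^l$, so each $f_{\m}$ is $N$-invariant. Take $\m\in M$ with $f_{\m}\ne0$, and put $w'=w+\sum m_j$. Then $w'\leqslant H_0k$, where $H_0$ does not depend on $k$ or $\m$. The function $f_{\m}(p+z)$ is a polynomial in $z\in U$, and it is homogeneous of degree $-w'$ in $p$. So by \eqref{eq:fermi} the mass of $f_{\m}$ is
\begin{equation}\label{eq:mass}
(1+|z|^2)^{d-w'}|f_{\m}(p+z)|^2\,dz\,d\vol_F(p).
\end{equation}

First consider the normal directions. For fixed $p$ the variables $y_j=|z_j|^2$ have, with respect to \eqref{eq:mass}, a joint density proportional to
$$
\Bigl(1+\sum_jy_j\Bigr)^{d-w'}\prod_jy_j^{m_j+s_j-1}.
$$
We use Dirichlet's integral
$$
\int_{y_j>0}\frac{\prod_jy_j^{a_j-1}\,dy}{(1+\sum_jy_j)^{a_0+a_1+\dots+a_l}}=\frac{(a_0-1)!\,(a_1-1)!\cdots(a_l-1)!}{(a_0+\dots+a_l-1)!}
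$$
with $a_j=m_j+s_j$ and $a_0=w-n$. It shows that the density is integrable and that the mean value of $y_j$ is $(m_j+s_j)/(w-n-1)$. Choose $g\in\J$ of type $\U$ with $\sum\alpha_jm_j<k$. Since $\age g<1$, for large $k$ the mean value of $\mu_g$ is at most
$$
\frac{k+1}{(k-1)(n+1)}\leqslant\frac1n.
$$
Hence in each fiber at most a quarter of the mass lies outside $T_{\U}(4/n)$.

Now consider the directions along $F$. There is nothing to do if $F/N$ is compact. Otherwise let $\xi$ be a cusp of $N$ in $F$ (see Remark \ref{rem:lattice}). The torus commutes with the vertical translations at $\xi$. So the expansion of $f_{\m}$ at $\xi$ contains only powers $q^m$ with $m\geqslant r_0k$. Integrate \eqref{eq:mass} over $z$ and over the horospheres of $F$ modulo the stabilizer of $\xi$. On the cusp neighbourhood in $F/N$ the height $h=h_\xi(p)$ gets a density of the form
$$
\sum_{m\geqslant r_0k}c_mh^{w'-d-1}e^{-2\pi mh},\qquad c_m\geqslant0.
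$$
For $h\geqslant H=\max(16,H_0)$ the logarithmic derivative of each nonzero term is at most $w'/h-2\pi k\leqslant-k$. Hence the mass of $f_{\m}$ on $\B/N$ is finite, and the part of it over $\{h>H+1\}$ is at most $e^{-k}$ times the total. There are finitely many cusps. So for large $k$ at most a quarter of the mass lies over the complement of a fixed $\Gamma_{\U}$-invariant closed set $F_0\subset F$ with compact quotient.

Let $\widetilde\Omega$ be the part of $T_{\U}(4/n)$ over $F_0$. Each $f_{\m}$, $\m\in M$, has at least half of its mass on $\B/N$ in $\widetilde\Omega/N$. This set is invariant under the torus, so different components $f_{\m}$ are orthogonal on it and on its complement. Thus $\Pi f$ also has at least half of its mass there, and $\Omega=\widetilde\Omega/\Gamma_{\U}$ is the required set.
\end{proof}

\section{Orbit spaces of large dimension}\label{sec:main}

\begin{theorem}\label{th:main}
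There are absolute constants $n_0$ and $c>0$ with the following property. Let $n\geqslant n_0$, and let $\Gamma\subset PU(n,1)$ be any lattice. Then $X=\B^n/\Gamma$ is a variety of general type, and
$$
\Vol(X)\geqslant(1-e^{-cn})\,n!\left(\frac{n+1}\pi\right)^n\vol X.
$$
\end{theorem}
\begin{proof}
By Proposition \ref{prop:ext} the space $S_k''$ embeds in $H^0(\widetilde X,kK_{\widetilde X})$. By Lemma \ref{lem:dim} and Propositions \ref{prop:cusps} and \ref{prop:fixed}
$$
\dim S_k''\geqslant(1-e^{-n}-e^{-cn}-o(1))\Bigl(\frac{n+1}\pi\Bigr)^nk^n\vol X.
$$
It remains to decrease $c$ and to take $n_0$ large.
\end{proof}

A variety of general type is not uniruled. This answers Question \ref{Q1} in large dimensions.

\begin{corollary}\label{cor:rat}
Let $M$ be a complete complex hyperbolic manifold of finite volume and of complex dimension $n\geqslant n_0$, and let $G$ be a finite group of its holomorphic isometries. Then $M/G$ is not uniruled. In particular, it is not birational to $\C P^n$ or to any toric variety.
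\end{corollary}

\begin{corollary}\label{cor:PL}
For $n\geqslant n_0$ the space $\B^n/\Gamma$ with its quotient piecewise linear structure is not piecewise linearly homeomorphic to $\C P^n$.
\end{corollary}
\begin{proof}
Assume the contrary. For a finite orthogonal group $G$ the space $\mathbb R^N/G$ is a piecewise linear manifold without boundary if and only if $G$ is generated by elements whose fixed spaces have codimension $2$ (see \cite{L16}, which completes the work of Mikhailova). So all stabilizers are generated by complex reflections. By the Shephard--Todd--Chevalley theorem $X$ is a smooth projective variety. A compact K\"ahler manifold homeomorphic to $\C P^n$ is biholomorphic to it, by the theorem of F.~Hirzebruch, K.~Kodaira and S.-T.~Yau (see \cite{To17}). This contradicts Theorem \ref{th:main}.
\end{proof}

The \emph{algebra of automorphic forms} of a lattice $\widetilde\Gamma\subset U(n,1)$ is the graded algebra spanned by the $\widetilde\Gamma$-invariant homogeneous holomorphic functions on the cone of negative vectors.

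\begin{corollary}\label{cor:free}
For $n\geqslant n_0$ no lattice in $U(n,1)$ has a free algebra of automorphic forms.
\end{corollary}
\begin{proof}
By Theorem \ref{th:main} the ratios of forms of equal degree make up the whole function field of $X$. If the algebra is free, then this is the function field of a weighted projective space, and $X$ is rational.
\end{proof}

\begin{corollary}\label{cor:fin}
Let $Y$ be a variety of dimension $n\geqslant n_0$. Up to conjugacy there are only finitely many lattices $\Gamma\subset PU(n,1)$ such that $\B^n/\Gamma$ is birational to $Y$.
\end{corollary}
\begin{proof}
By Theorem \ref{th:main} the covolume of $\Gamma$ is bounded in terms of $n$ and $\Vol(Y)$. For $n\geqslant2$ there are finitely many conjugacy classes of lattices of bounded covolume in $PU(n,1)$, by the theorem of H.-C.~Wang \cite{W72}.
\end{proof}

\begin{remark}
The constant $n_0$ given by our proof is enormous, because of the iteration in Lemma \ref{lem:unitary}, and we have not computed it. Also, Theorem \ref{th:main} does not exclude lattices generated by complex reflections in large dimensions. It shows that their orbit spaces would be of general type, unlike those in \cite{DM86,CHL05,ACT11}.
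\end{remark}

\begin{problem}
Find the least possible value of $n_0$.
\end{problem}

\end{document}
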